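\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\kk}{\Bbbk}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\SPP}{\mathsf{SPP}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\sharpP}{\#\mathsf P}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]

\title{Decomposing the Specht module of a diagram\\ is PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every finite set of boxes $D$ defines a Specht module $V^D$. For skew shapes, its decomposition is given by the Littlewood--Richardson rule. Extending that rule to all diagrams is a problem going back to James and Peel (1979). We prove that determining the multiplicities in $V^D$ is $\PSPACE$-complete. Hence there is no combinatorial rule for them, even one with signs, unless $\PSPACE=\PP$. The same holds for $\dim V^D$. The proof shows that the span of any family of polynomials generated by a branching program with labels $z_a-z_b$ is a multiplicity space of a Specht module. It also gives, for every prime $p$, a diagram with $O(\log^2p)$ boxes whose Specht module has smaller dimension in characteristic $p$ than in characteristic $0$. In the positive direction, we prove that Liu's conjecture relating $V^D$ to a subvariety of the Grassmannian, known to fail as an equality, holds for every diagram as an inequality and as an equality of supports.
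\end{abstract}

\section{Introduction}

A \emph{diagram} is a finite set $D\subset\ZZ_{>0}^2$ of boxes. Put $n=|D|$ and let the symmetric group $\Sigma_n$ permute the boxes. Let $R(D)$ be the sum of the permutations preserving each row, and $C(D)$ the signed sum of those preserving each column. The \emph{Specht module} of $D$ over a commutative ring $\kk$ is
\[
V^D_\kk=\kk[\Sigma_n]\,C(D)R(D)\ \subseteq\ M^D_\kk=\kk[\Sigma_n]\,R(D).
\]
We write $V^D=V^D_\QQ$. Young diagrams of partitions $\lambda$ give the irreducible representations $V^\lambda$. Let $m_\lambda(D)$ be the multiplicity of $V^\lambda$ in $V^D$.

\subsection*{Previous work}

For skew shapes, the $m_\lambda(D)$ are the Littlewood--Richardson coefficients. James and Peel \cite{JP} used general diagrams to construct a Specht series for skew shapes over every field. Rules for $m_\lambda(D)$ have since been found for several classes: column-convex and percentage-avoiding diagrams by Reiner and Shimozono \cite{RS1,RS2}, and forests by Liu \cite{LiuForest}. Magyar \cite{Magyar} gave a character formula for northwest diagrams. Pawlowski \cite{PawPositroid} identified the classes of positroid varieties with characters of certain diagrams.

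In \cite{LiuLR}, Liu turned Coskun's geometric Littlewood--Richardson rule into an algorithm that deforms diagrams, and showed that it decomposes the Specht module of every intermediate diagram. That paper points to three general problems: to decompose $V^D$ for arbitrary $D$, to compute the kernels of the James--Peel maps between these modules, and to explain the connection with the Grassmannian. For the third, Liu conjectured a precise answer \cite{LiuThesis}. Pawlowski \cite{PawLiu} disproved it, and showed that it survives as an inequality for the varieties of permutation diagrams. The decomposition problem has remained open; see also \cite[\S3]{LiuForest} and \cite[\S2]{PawLiu}.

We use the standard formalization of a combinatorial rule \cite{Pak}. A function is in $\sharpP$ if it counts objects of polynomial size that can be recognized in polynomial time. Littlewood--Richardson tableaux and runs of Liu's algorithm are such objects. A function is in $\GapP$ if it is a difference of two $\sharpP$ functions, that is, if it has a rule with signs. Kronecker, plethysm and Schubert coefficients all lie in $\GapP$ (see \cite{Pak}). Hodges and Yin \cite{HY} recently placed Schubert coefficients in $\sharpP$ under a derandomization hypothesis. On the negative side, Ikenmeyer, Pak and Panova \cite{IPP} showed that squares of symmetric group characters are not in $\sharpP$ unless the polynomial hierarchy collapses. Those numbers are still in $\GapP$. I know of no earlier result excluding a signed rule for a classical family of multiplicities.

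\subsection*{Results}

A diagram is given as a $0$--$1$ matrix and a partition is given in unary. The class $\SPP$ consists of the languages whose indicator function is in $\GapP$. The class $\PP$ consists of the languages $\{x:f(x)>0\}$ with $f\in\GapP$. One has $\SPP\subseteq\PP\subseteq\PSPACE$ \cite{FFK}, and $\PSPACE=\PP$ would collapse the counting hierarchy.

\begin{mainthm}\label{thm:hard}
For every language $\mathcal L\in\PSPACE$ there is a polynomial-time algorithm that converts a string $x$ into a diagram $D$, a rectangular partition $\lambda$ and an integer $K$ such that
\[
m_\lambda(D)=\begin{cases}K&\text{if }x\in\mathcal L,\\ K-1&\text{if }x\notin\mathcal L.\end{cases}
\]
Deciding whether $m_\lambda(D)$ equals a given binary integer is $\PSPACE$-complete. The function $(D,\lambda)\mapsto m_\lambda(D)$ lies in $\GapP$ if and only if $\PSPACE=\SPP$.
\end{mainthm}

So, barring this collapse, general diagrams have no Littlewood--Richardson rule, with or without signs. The ``if'' direction shows that the complexity assumption cannot be weakened. The obstruction extends to standard tableaux, to semistandard tableaux, and to Liu's question about kernels.

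\begin{maincor}\label{cor:other}
Unless $\PSPACE=\PP$, none of the following functions is in $\GapP$:
\begin{enumerate}
\item[(a)] the dimension of $V^D$;
\item[(b)] the weight multiplicities of the Schur module of $D$, or of its flagged Weyl module;
\item[(c)] the multiplicity of $V^\lambda$ in the kernel of a James--Peel map $V^D\to V^{D^A}$.
\end{enumerate}
\end{maincor}

The next result involves no complexity theory. Let $\varepsilon(D)$ be the exponent of the torsion subgroup of $M^D_\ZZ/V^D_\ZZ$. Since $V^D_{\FF_p}$ is the image of $V^D_\ZZ$ in $M^D_\ZZ/pM^D_\ZZ$, we have $\dim V^D_{\FF_p}<\dim V^D_\QQ$ exactly when $p$ divides $\varepsilon(D)$. For skew shapes $\varepsilon(D)=1$ \cite{JP}.

\begin{mainthm}\label{thm:torsion}
For every prime $p$ there is a diagram $D$ with $O(\log^2p)$ boxes such that $\dim V^D_{\FF_p}<\dim V^D_\QQ$. For each fixed prime $p$ and all large $s$, there is a diagram $D$ with $O(s^4)$ boxes such that $p^{2^{s-1}}$ divides $\varepsilon(D)$.
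\end{mainthm}

In particular, general diagrams have no characteristic-free Specht series. The dimension can drop for primes as large as $e^{c\sqrt n}$, although $\FF_p[\Sigma_n]$ is semisimple for all $p>n$.

Both theorems come from one construction. Let $z_1,\dots,z_r$ be indeterminates and put $z_0=0$. A \emph{branching program} $\Gamma$ is a finite acyclic directed multigraph with two distinct marked vertices $v_{\rm in}$ and $v_{\rm out}$, in which each edge has a label $z_a-z_b$ with $a\ne b$ in $\{0,\dots,r\}$. A \emph{path} will mean a directed path from $v_{\rm in}$ to $v_{\rm out}$. We assume that a path exists, that no vertex is isolated, and that every variable occurs. For a path $\pi$, let $w_\pi$ be the product of its labels. Let $W_\kk(\Gamma)\subseteq\kk[z_1,\dots,z_r]$ be the $\kk$-span of the $w_\pi$.

\begin{mainthm}[Universality]\label{thm:univ}
From a branching program $\Gamma$ with $E$ edges one can construct in polynomial time a diagram $D$ with $Nk$ boxes, where $N=7E$ and $k\le 10E+3$, such that
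\begin{enumerate}
\item[(a)] $m_{(N^k)}(D)=\dim W_\QQ(\Gamma)$;
\item[(b)] the torsion subgroup of $\ZZ[z]/W_\ZZ(\Gamma)$ is annihilated by $2^{3E}(N!)^k\,\varepsilon(D)$.
\end{enumerate}
\end{mainthm}

Finally we turn to the Grassmannian. For $D\subseteq[a]\times[b]$, let $\Mat_D\subseteq\operatorname{Hom}(\CC^a,\CC^b)$ be the space of matrices supported on $D$. Here box $(i,j)$ records the $j$th coordinate of the image of the $i$th basis vector. Let $Y_D\subseteq G(a,a+b)$ be the closure of the set of their graphs. For a partition $\lambda\subseteq a\times b$ of $n$, with Schubert class $\sigma_\lambda$, put
\[
c_\lambda(D)=\int_{Y_D}\sigma_\lambda .
\]
In the terminology of \cite{LiuThesis,PawLiu}, $Y_D$ is the diagram variety of the complement of $D$. By Magyar's complementation theorem (recalled in Section~\ref{sec:other}), Liu's conjecture is the statement $c_\lambda(D)=m_\lambda(D)$.

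\begin{mainthm}\label{thm:geom}
For all $D$ and $\lambda$ we have $c_\lambda(D)\le m_\lambda(D)$, and $c_\lambda(D)=0$ if and only if $m_\lambda(D)=0$. In particular, Liu's conjecture holds whenever $V^D$ is multiplicity-free. Deciding whether $m_\lambda(D)>0$ is in randomized polynomial time $\mathsf{RP}$.
\end{mainthm}

Thus the set of constituents of $V^D$ is determined by geometry and membership in it is easy to test, while the multiplicities encode arbitrary polynomial-space computations.

\section{Products of minors}\label{sec:model}

We regard the columns of $D$ as subsets $C_1,C_2,\dots$ of its set of rows. Let $X$ be a matrix of indeterminates with $k$ columns and with rows indexed by the rows of $D$. A \emph{minor on $C$} is a $|C|\times|C|$ minor of $X$ with row set $C$. The \emph{Schur module} $S^k_D(\kk)$ is the $\kk$-span of the products
\[
\prod_j(\text{a minor on }C_j).
\]
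It is graded by the degrees in the columns of $X$, and $\GL_k$ acts on it by right multiplication of $X$. We use three standard facts; compare \cite[Ch.~8]{Fulton} and \cite{Magyar}.

\begin{enumerate}
\item[(S1)] The module $S^k_D(\QQ)$ is the image of $(\QQ^k)^{\otimes n}$ under $C(D)R(D)$. By Schur--Weyl duality it is isomorphic to $\bigoplus_\lambda S_\lambda(\QQ^k)^{\oplus m_\lambda(D)}$. Hence, if $n=Nk$, its $\SL_k$-invariants have dimension $m_{(N^k)}(D)$. They satisfy $F(X\gamma)=\det(\gamma)^NF(X)$ for $\gamma\in\GL_k$.

\item[(S2)] Take $k=n$. Regard $\sigma\in\Sigma_n$ as a bijection $D\to[n]$, and identify $\sigma R(D)$ with the monomial $\prod_{(i,j)\in D}X_{i,\sigma(i,j)}$. Then $\sigma C(D)R(D)$ becomes a product of minors, up to sign. So $V^D_\kk$ is the part of $S^n_D(\kk)$ of degree one in every column of $X$.

\item[(S3)] If $P$ is an integer $k'\times k$ matrix, the substitution $X=X'P$ maps $S_D^k(\kk)$ into $S_D^{k'}(\kk)$. This is the Cauchy--Binet formula.
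\end{enumerate}

\section{Diagrams from lists}

In a Schur module, each minor may use any columns of $X$. We first show that adding rows to the diagram lets us restrict each minor to a prescribed list of columns.

Let $\mathcal A$ be a set of $k$ \emph{letters}, partitioned into \emph{blocks}. Let $A$ be a $2\times k$ matrix of indeterminates whose column indexed by $l\in\mathcal A$ is $(x_l,y_l)^T$. Write $[l,l']=x_ly_{l'}-x_{l'}y_l$.

Let $L_1,\dots,L_N\subseteq\mathcal A$ be \emph{lists}. Each is a union of blocks and has at least two letters. Put
\[
U_\kk=\operatorname{span}_\kk\Big\{\prod_{j=1}^N[l_j,l_j']\ :\ l_j,l'_j\in L_j\Big\}.
\]
For a block $B$, let $\nu_B$ be the number of $j$ with $B\subseteq L_j$. Fix integers $d_B$ with
\begin{equation}\label{eq:deg}
0\le d_B\le\nu_B,\qquad \sum_B d_B|B|=2N.
\end{equation}
The block diagonal group $G=\prod_B\GL_{|B|}$ preserves $U_\QQ$. Define
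\[
U^d=\Big\{f\in U_\QQ\ :\ f(Ah)=\prod_B\det(h_B)^{d_B}f(A)\text{ for all }h\in G\Big\}.
\]

Let $D$ be the diagram with row set $\{\mathsf x,\mathsf y\}\sqcup\mathcal A$ and the following columns:
\begin{itemize}
\item the column $C_j=\{\mathsf x,\mathsf y\}\cup(\mathcal A\setminus L_j)$, for each $j=1,\dots,N$;
\item $\nu_B-d_B$ copies of the column $B$, for each block $B$.
\end{itemize}
Since $\sum_B\nu_B|B|=\sum_j|L_j|$, it has $Nk$ boxes. We write the matrix $X$ as a pair $(A,g)$. Here $A$ consists of the rows $\mathsf x,\mathsf y$, and $g$ is the remaining square matrix, with rows and columns indexed by $\mathcal A$.

\begin{lemma}\label{lem:frame}
Setting $g=I$ maps $S^k_D(\kk)$ into $U_\kk$. It induces an isomorphism $S^k_D(\QQ)^{\SL_k}\to U^d$, whose inverse sends $f$ to $\det(g)^Nf(Ag^{-1})$. In particular, $m_{(N^k)}(D)=\dim U^d$.
\end{lemma}

\begin{proof}
At $g=I$, a minor on $B$ is $0$ or $\pm1$. A minor on $C_j$ is $0$ or $\pm[l,l']$ with $l,l'\in L_j$. This gives the first statement.

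Each column of $D$ either contains $B$ or is disjoint from it, and exactly $N-d_B$ columns contain it. So every $F\in S^k_D(\QQ)$ satisfies
\begin{equation}\label{eq:left}
F(A,hg)=\prod_B\det(h_B)^{N-d_B}\,F(A,g)\qquad(h\in G).
\end{equation}
Suppose that $F$ is $\SL_k$-invariant, and put $f(A)=F(A,I)$. By (S1), $F(A,g)=\det(g)^Nf(Ag^{-1})$, so $f$ determines $F$. Also $f(Ah)=\det(h)^NF(A,h^{-1})$, so \eqref{eq:left} shows that $f\in U^d$.

Conversely, let $f\in U^d$ and define $F(A,g)=\det(g)^Nf(Ag^{-1})$. This function is $\SL_k$-invariant and satisfies \eqref{eq:left}. We must show that it lies in $S^k_D(\QQ)$.

For distinct $l,l'\in L_j$, Cramer's rule says that $\det(g)\cdot[l,l'](Ag^{-1})$ is, up to sign, the $k\times k$ minor of $X$ on the rows $\{\mathsf x,\mathsf y\}\cup(\mathcal A\setminus\{l,l'\})$. These rows include $C_j$. By Laplace expansion, this minor is a combination of minors on $C_j$ with coefficients in $\QQ[g]$. Therefore $F\in J\cdot\QQ[g]$, where $J$ is the span of the products $\prod_{j=1}^N(\text{a minor on }C_j)$.

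Let $G$ act on polynomials by $g\mapsto hg$. It acts on $J$ by the character $\prod_B\det(h_B)^{N-\nu_B}$. The multiplication map $J\otimes\QQ[g]\to\QQ[A,g]$ is equivariant, and $G$ is reductive. So \eqref{eq:left} implies $F\in J\cdot J'$, where $J'\subseteq\QQ[g]$ is the space of semi-invariants of character $\prod_B\det(h_B)^{\nu_B-d_B}$. By the first fundamental theorem of invariant theory for the groups $\SL_{|B|}$, the space $J'$ is spanned by products containing $\nu_B-d_B$ minors on $B$ for each block $B$. Hence $J\cdot J'=S^k_D(\QQ)$.
\end{proof}

\section{Proof of Theorem \ref{thm:univ}}

We choose lists and degrees so that the only possible choices of minors correspond to paths of $\Gamma$. Different paths use the auxiliary letters differently, and this could destroy the linear relations among the $w_\pi$. Blocks with two letters prevent that, through the Pl\"ucker relation
\begin{equation}\label{eq:plucker}
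[a,l][b,l']-[a,l'][b,l]=[a,b]\,[l,l'].
\end{equation}
After antisymmetrization, the block $\{l,l'\}$ contributes the same factor $[l,l']$ whichever letters $a,b$ it was paired with.

\subsection*{The construction}

The blocks are:
\begin{itemize}
\item one letter for each \emph{point} in $\{0,1,\dots,r,\infty,*\}$;
\item one letter for each vertex of $\Gamma$;
\item three two-letter blocks $B_{e,1},B_{e,2},B_{e,3}$ for each edge $e$.
\end{itemize}
There are at most $2E$ variables and at most $2E$ vertices, so $k\le10E+3$.

Let $e$ be an edge with label $z_a-z_b$. Write $B_{e,0}$ and $B_{e,4}$ for the one-letter blocks of its tail and its head. Define points
\[
(a_0,a_1,a_2,a_3)=(0,a,\infty,0),\qquad (b_1,b_2,b_3)=(\infty,b,*).
\]
The edge $e$ contributes seven lists:
\[
L_{e,i}=\{a_i\}\cup B_{e,i}\cup B_{e,i+1}\quad(0\le i\le3),\qquad
L'_{e,i}=\{b_i\}\cup B_{e,i}\quad(1\le i\le 3).
\]
Thus $N=7E$, and every list contains exactly one point.

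For a point $p$ put $d_p=\nu_p$. For a two-letter block $B$ put $d_B=1$. For a vertex $v$ put
\[
d_v=\operatorname{outdeg}(v)-\delta_{v,v_{\rm in}}+\delta_{v,v_{\rm out}}.
\]
The inequalities in \eqref{eq:deg} hold because $\Gamma$ has a path and $\nu_v=\operatorname{outdeg}(v)+\operatorname{indeg}(v)$. The sum in \eqref{eq:deg} is $7E+6E+E=2N$. Let $D$ be the diagram of Lemma~\ref{lem:frame}.

Define rational functions
\[
\zeta_a=\frac{[a,0]\,[*,\infty]}{[a,\infty]\,[0,*]}\qquad(0\le a\le r).
\]
Then $\zeta_0=0$. The functions $\zeta_1,\dots,\zeta_r$ are algebraically independent: if the columns indexed by $a$, $\infty$ and $*$ are specialized to $(z_a,1)$, $(1,0)$ and $(-1,1)$, then $\zeta_a$ becomes $z_a$. Define the nonzero polynomial
\[
H=\prod_{\text{blocks }\{l,l'\}}[l,l']\cdot\prod_{\text{vertices }v}[0,v]^{d_v}\cdot\prod_{\text{edges }e}[a,\infty][\infty,b][0,*],
\]
where $z_a-z_b$ is the label of $e$ in the last product.

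Call a nonzero product $\prod_j[l_j,l'_j]$ with $l_j,l_j'\in L_j$ \emph{admissible} if it has degree $d_B$ in each letter of each block $B$. Let $\tau_B$ exchange the two letters of a two-letter block $B$, and let $\theta=\prod_B(1-\tau_B)$, the product being over the $3E$ two-letter blocks.

\begin{lemma}\label{lem:paths}
If $u$ is admissible, then $\theta u=\pm H\,w_\pi(\zeta)$ for some path $\pi$. Every path arises in this way.
\end{lemma}

\begin{proof}
Since $d_p=\nu_p$ for each point $p$, every factor of $u$ uses the point in its list. So the factor from $L'_{e,i}$ pairs $b_i$ with a letter of $B_{e,i}$. The factor from $L_{e,i}$ pairs $a_i$ either with a letter of $B_{e,i}$ or with a letter of $B_{e,i+1}$. We say that it goes \emph{left} or \emph{right}, respectively.

For $1\le i\le3$, the block $B_{e,i}$ has total degree two, and $L'_{e,i}$ uses it once. So exactly one of $L_{e,i-1}$ and $L_{e,i}$ uses it. Hence the four factors from $L_{e,0},\dots,L_{e,3}$ all go left or all go right. Call $e$ \emph{off} in the first case and \emph{on} in the second. An edge that is off contributes $[0,v]$ for its tail $v$. An edge that is on contributes $[0,v]$ for its head $v$.

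The degree condition at a vertex $v$ therefore says
\[
\#\{\text{on edges leaving }v\}-\#\{\text{on edges entering }v\}=\delta_{v,v_{\rm in}}-\delta_{v,v_{\rm out}}.
\]
As $\Gamma$ is acyclic, this holds exactly when the on edges form a path $\pi$. Conversely, any path gives an admissible product, by distributing the two letters of each $B_{e,i}$ between the two factors that use this block.

Now apply $\theta$ and use \eqref{eq:plucker}. Up to sign, the block $B_{e,i}=\{l,l'\}$ contributes $[l,l'][a_i,b_i]$ if $e$ is off, and $[l,l'][a_{i-1},b_i]$ if $e$ is on. So $\theta u$ is $\pm H$ times the product over $e\in\pi$ of
\[
\prod_{i=1}^3\frac{[a_{i-1},b_i]}{[a_i,b_i]}
=\frac{[0,\infty][a,b][\infty,*]}{[a,\infty][\infty,b][0,*]}
=\frac{[*,\infty]}{[0,*]}\cdot\frac{[a,0][b,\infty]-[a,\infty][b,0]}{[a,\infty][b,\infty]}
=\zeta_a-\zeta_b .
\]
The middle equality is again \eqref{eq:plucker}.
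\end{proof}

\subsection*{Proof of (a)}

An element $f\in U^d$ is a linear combination of admissible products, and $\theta f=2^{3E}f$. By Lemma~\ref{lem:paths}, $f$ lies in the span of the polynomials $Hw_\pi(\zeta)$. Conversely, each $Hw_\pi(\zeta)$ lies in $\theta U_\QQ\subseteq U_\QQ$. It lies in $U^d$, because it has the required degree in each one-letter block and involves each two-letter block only through a single factor $[l,l']$.

Thus $w\mapsto Hw(\zeta)$ maps $W_\QQ(\Gamma)$ onto $U^d$. It is injective because $\zeta_1,\dots,\zeta_r$ are algebraically independent. Lemma~\ref{lem:frame} now gives (a).

\subsection*{Proof of (b)}

Let $w\in\ZZ[z]\cap W_\QQ(\Gamma)$. Put
\[
f=Hw(\zeta)\in U^d,\qquad F=\det(g)^Nf(Ag^{-1})\in S^k_D(\QQ).
\]
The polynomial $f$ has integer coefficients after multiplication by a suitable product of brackets. Brackets are primitive polynomials, so $f$ has integer coefficients by Gauss's lemma. The same argument with $\det(g)$ shows that $F$ has integer coefficients.

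The polynomial $F$ has degree $N$ in each of the $k$ columns of $X$. Replace each column by a sum of $N$ new columns, and let $\widetilde F$ be the part of the result that has degree one in each new column. By (S2) and (S3), $\widetilde F\in M^D_\ZZ\cap V^D_\QQ$. Hence $\varepsilon(D)\widetilde F\in V^D_\ZZ$.

Setting each new column equal to the column it came from sends $\widetilde F$ to $(N!)^kF$. Put $\kappa=(N!)^k\varepsilon(D)$. By (S3), $\kappa F\in S^k_D(\ZZ)$. Setting $g=I$ gives $\kappa f\in U_\ZZ$. Comparing degrees in the letters, $\kappa f$ is an integer combination of admissible products. Applying $\theta$ and Lemma~\ref{lem:paths} gives $2^{3E}\kappa w\in W_\ZZ(\Gamma)$. \qed

\section{Encoding computations}

We now construct branching programs for which $\ZZ[z]/W_\ZZ(\Gamma)$ records the result of a long computation. The idea of encoding machine steps by binomial relations is familiar from the work of Mayr and Meyer \cite{MM}.

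A \emph{system} consists of a nonempty finite set $Q$ of states, an integer $b\ge0$, and a list of rules. It presents an abelian group $\mathcal G$ with generators $(q,w)$, for $q\in Q$ and $w\in\{0,1\}^b$. A \emph{subcube} of $\{0,1\}^b$ is a subset obtained by fixing some of the bits. Each rule imposes one of the following families of relations:
\begin{enumerate}
\item[(R1)] $(q,w)=0$ for all $w$ in a given subcube;
\item[(R2)] $(q,w)=(q',w)$ for all $w$ in a given subcube, where $q\ne q'$;
\item[(R3)] $(q,w)=(q,w')$ whenever $w$ and $w'$ differ only in a given bit;
\item[(R4)] $(q,w)=(q',w)+(q'',w)$ for all $w$.
\end{enumerate}

\begin{lemma}\label{lem:system}
From a system with $\rho$ rules one can compute in polynomial time an integer $K$ and a branching program $\Gamma$ with $O((|Q|+\rho)(b+1))$ edges such that
\[
\dim W_\QQ(\Gamma)=K-\operatorname{rank}\mathcal G,
\]
and such that $\ZZ[z]/W_\ZZ(\Gamma)$ and $\mathcal G$ have isomorphic torsion subgroups.
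\end{lemma}

\begin{proof}
We first change the presentation. For each rule of type (R4), add two new states $\alpha,\beta$. Call the enlarged state set $\widetilde Q$. Take generators $(q,\sigma,w)$ with $q\in\widetilde Q$ and an extra bit $\sigma$. Impose $(q,0,w)=(q,1,w)$ for all $q\in Q$ and all $w$. Impose the rules of types (R1)--(R3) with $\sigma=0$. Replace each rule of type (R4) by the following relations, for all $w$:
\begin{gather*}
(\alpha,0,w)=(q,0,w),\quad(\alpha,1,w)=(q',1,w),\quad(\beta,0,w)=(q'',0,w),\quad(\beta,1,w)=0,\\
(\alpha,0,w)-(\alpha,1,w)-(\beta,0,w)+(\beta,1,w)=0.
\end{gather*}
Eliminating the new generators shows that this presents $\mathcal G$.

Take as the variables $z$ the symbols $s_q$ for $q\in\widetilde Q$ and $t_{i,0},t_{i,1}$ for $0\le i\le b$. Identify $(q,\sigma,w)$ with the monomial $s_q\,t_{0,\sigma}\prod_{i=1}^bt_{i,w_i}$. There are $K=2^{b+1}|\widetilde Q|$ such monomials, and they span a direct summand of the abelian group $\ZZ[z]$.

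Each family of relations now consists of all products of $b+2$ factors, where each factor is chosen independently from a set of one or two allowed labels. For example, the last family above consists of the products
\[
(s_\alpha-s_\beta)(t_{0,0}-t_{0,1})\prod_{i=1}^bt_{i,w_i}.
\]
Such a family is the set of path products of a chain of $b+2$ single or double edges. Join all these chains in parallel from $v_{\rm in}$ to $v_{\rm out}$. Then $W_\ZZ(\Gamma)$ is exactly the subgroup of relations, which proves both claims.
\end{proof}

A \emph{machine} has $b$ bits of memory and finitely many states, including two halting states $\mathrm{acc}$ and $\mathrm{rej}$. Every other state carries one of these instructions:
\begin{itemize}
\item \emph{test} a specified bit and, according to its value, go to one of two specified states;
\item \emph{write} a specified value in a specified bit and go to a specified state;
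\item \emph{tick}: leave the memory unchanged and go to a specified state.
\end{itemize}
At most one state ticks. A \emph{configuration} is a pair $(q,w)$ of a state and memory contents. We require the machine to halt from \emph{every} configuration.

\begin{lemma}\label{lem:machine}
Given a machine with $\ell$ states, a starting configuration and an integer $c\ge2$, one can construct in polynomial time a system with the same $b$ and with $O(\ell+b+\log c)$ states and rules such that
\[
\mathcal G\cong\begin{cases}\ZZ/c^{T}\ZZ&\text{if the machine accepts after exactly $T$ ticks},\\ \ZZ&\text{if the machine rejects.}\end{cases}
\]
\end{lemma}

\begin{proof}
We first impose that each non-halting configuration equals its successor, or $c$ times its successor in the case of a tick. A test requires two rules (R2). Writing $\sigma$ in bit $i$ requires the rule (R3) for bit $i$, together with (R2) on the subcube $w_i=\sigma$. The relations $(q,w)=c\,(q',w)$ are obtained by repeated doubling and adding, with $O(\log c)$ auxiliary states and rules (R4).

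The auxiliary generators can be eliminated. Since the successor map has no cycles, so can the non-halting configurations. The group presented so far is therefore free on the halting configurations.

Next impose $(\mathrm{rej},w)=0$ for all $w$, and identify all the $(\mathrm{acc},w)$ using $b$ rules (R3). The group is now $\ZZ$. The starting configuration represents $c^T$ if the machine accepts after $T$ ticks, and $0$ if it rejects. Finally, set the starting configuration equal to zero, using (R1).
\end{proof}

We ensure halting with a counter of $s$ bits. A \emph{clocked loop} repeats two phases. It first runs a \emph{body}, which has no cycles among its states and does not write to the counter. It then adds one to the counter, and halts if the counter overflows. The second phase needs $O(s)$ tests and writes, again with no cycles. From any configuration, the machine halts or reaches the start of the body. After that, each pass increases the counter. So the machine halts from every configuration.

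\begin{proof}[Proof of Theorem \ref{thm:hard}]
Let $\mathcal L$ be decided by a Turing machine using polynomial space. On input $x$ it halts in fewer than $2^s$ steps, where $s$ is polynomial in $|x|$. We let its halting configurations repeat forever. One step is computed by a Boolean circuit of polynomial size. Evaluating the gates in order in scratch bits and then copying the result gives a body of polynomial size that simulates one step. Let the body jump to $\mathrm{acc}$ if the simulated configuration is accepting, and let overflow lead to $\mathrm{rej}$. Use no ticks, and start with the initial configuration on $x$ and counter zero.

By Lemma~\ref{lem:machine}, $\mathcal G=0$ if $x\in\mathcal L$, and $\mathcal G=\ZZ$ otherwise. Lemma~\ref{lem:system} and Theorem~\ref{thm:univ}(a) give the required $D$, $\lambda$ and $K$.

For the upper bound, the Young symmetrizer $C(\lambda)R(\lambda)$ is a nonzero multiple of a primitive idempotent. So $m_\lambda(D)$ is the rank of the linear map
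\[
u\longmapsto C(\lambda)R(\lambda)\,u\,C(D)R(D)
\]
on $\QQ[\Sigma_n]$. Its matrix has size $n!$, and each entry is an integer computable in polynomial space. The rank of an integer matrix is computable in uniform $\mathsf{NC}$ \cite{Mulmuley}, hence in space polylogarithmic in the size of the matrix \cite{Borodin}. Recomputing entries as needed, we obtain $m_\lambda(D)$ in polynomial space. This proves $\PSPACE$-completeness.

If $m_\lambda(D)$ is in $\GapP$, then so is the indicator function $m_\lambda(D)-K+1$ of $\mathcal L$. Hence $\PSPACE=\SPP$. Conversely, assume $\PSPACE=\SPP$. Then the $i$th binary digit of $m_\lambda(D)$ is a $\GapP$ function of $(D,\lambda,i)$. There are polynomially many digits, since $m_\lambda(D)\le n!$. By the closure of $\GapP$ under sums and products \cite{FFK}, $m_\lambda(D)$ is in $\GapP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
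Fix $p$ and take $c=p$. Use a clocked loop whose body is a single tick, and let overflow lead to $\mathrm{acc}$. Started with counter zero, it ticks $2^s$ times. So $\mathcal G$ is cyclic of order $p^{2^s}$. Lemma~\ref{lem:system} gives a branching program with $E=O(s^2)$ edges, and Theorem~\ref{thm:univ} gives a diagram with $Nk=O(s^4)$ boxes. The $p$-adic valuation of $2^{3E}(N!)^k$ is at most $3E+Nk=O(s^4)$. By Theorem~\ref{thm:univ}(b), $p^{2^{s-1}}$ divides $\varepsilon(D)$ for large $s$.

For the first assertion, use the machine with no memory that ticks once and accepts. Then $\mathcal G=\ZZ/p\ZZ$ and $E=O(\log p)$, so $D$ has $O(\log^2p)$ boxes. For all but finitely many $p$ we have $p>N=7E$. Then $p$ does not divide $2^{3E}(N!)^k$, so it divides $\varepsilon(D)$. The finitely many remaining primes are covered by the previous paragraph.
\end{proof}

\section{Proof of Corollary \ref{cor:other}}\label{sec:other}

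\paragraph{(a) Dimensions.}
For $\lambda\subseteq a\times b$, put $\lambda^\vee=(b-\lambda_a,\dots,b-\lambda_1)$. We use Magyar's complementation theorem (\cite{Magyar}; see also \cite[Theorem 2.4]{PawLiu}): if $D\subseteq[a]\times[b]$ has complement $D^c$, then
\[
V^{D^c}\cong\bigoplus_\lambda(V^{\lambda^\vee})^{\oplus m_\lambda(D)}.
\]

Write $f^\lambda=\dim V^\lambda$, and let $h_\lambda(i,j)$ denote a hook length. For $|\lambda|=n$, the Frobenius formula gives
\[
f^{\lambda^\vee}=(ab-n)!\ \frac{\prod_{1\le i<i'\le a}(\lambda_i-\lambda_{i'}+i'-i)}{\prod_{i=1}^a(b-1+i-\lambda_i)!}.
\]
Divide this by the same formula for the empty partition. The ratio of the Vandermonde products is $\dim S_\lambda(\QQ^a)$, which is given by the hook-content formula. We get
\begin{equation}\label{eq:hook}
f^{\lambda^\vee}=f^{(b^a)}\,\frac{(ab-n)!}{(ab)!}\prod_{(i,j)\in\lambda}\frac{(a+j-i)(b+i-j)}{h_\lambda(i,j)}.
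\end{equation}

Let $D$ have $n=Nk$ boxes. After deleting empty rows and columns, $D\subseteq[n]\times[n]$. Consider the polynomial
\[
P(t)=\sum_{\lambda\vdash n}m_\lambda(D)\prod_{(i,j)\in\lambda}\frac{(k+t+j-i)(N+t+i-j)}{h_\lambda(i,j)},
\]
which has degree at most $2n$. For an integer $t\ge n$, let $D_t$ be the complement of $D$ in $[k+t]\times[N+t]$. By \eqref{eq:hook}, $P(t)$ is an explicit rational multiple of $\dim V^{D_t}$. At $t=0$, the term of $\lambda$ vanishes if $\lambda$ contains the box $(k+1,1)$ or the box $(1,N+1)$. Only $\lambda=(N^k)$ remains, and its coefficient is positive.

Lagrange interpolation now gives
\[
r\cdot m_{(N^k)}(D)=\sum_{t=n}^{3n}r_t\dim V^{D_t},
\]
with integers $r>0$ and $r_t$ computable in polynomial time. Suppose that $\dim V^D$ is in $\GapP$. In the notation of Theorem~\ref{thm:hard}, $r\cdot(m_\lambda(D)-K+1)$ is then a $\GapP$ function of $x$. It is positive exactly when $x\in\mathcal L$. So $\PSPACE=\PP$.

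\paragraph{(b) Weights.}
Let $K_{D,\mu}$ be the dimension of the $\mu$-weight space of $S^k_D(\QQ)$, and let $\delta=(k-1,\dots,1,0)$. For $\lambda$ with at most $k$ parts, the Weyl character formula gives
\[
m_\lambda(D)=\sum_{\sigma\in\Sigma_k}\operatorname{sgn}(\sigma)\,K_{D,\lambda+\delta-\sigma\delta}.
\]
The class $\GapP$ is closed under such exponential sums \cite{FFK}, so Theorem~\ref{thm:hard} applies.

The flagged Weyl module is obtained by setting $X_{ij}=0$ for $j>i$ in the products of minors, again graded by column degrees. If $D$ is first shifted down by $k$ rows, this does not affect products that use only the first $k$ columns of $X$. So every $K_{D,\mu}$ is also a weight multiplicity of a flagged Weyl module.

\paragraph{(c) Kernels.}
Given rows $i_1,i_2$, let $D^A$ be obtained from $D$ by moving each box of row $i_1$ to row $i_2$ within its column, if that position is empty. The James--Peel map $V^D\to V^{D^A}$ sends $C(D)R(D)$ to $C(D^A)R(D^A)$ \cite[proof of Proposition 4.3]{LiuLR}, so it is surjective.

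Bubble sort gives a sequence of at most $n^2$ such moves that pushes the boxes of every column to the top. Up to the order of its columns, the result is the Young diagram of a partition $\nu$. So $m_\lambda(D)$ equals $\delta_{\lambda\nu}$ plus the sum of the multiplicities of $V^\lambda$ in the kernels of these maps. Again Theorem~\ref{thm:hard} applies. \qed

\section{Proof of Theorem \ref{thm:geom}}

We work over $\CC$, and first express $m_\lambda(D)$ as the rank of a tensor. Put $U_1=(\CC^a)^*$ and $U_2=\CC^b$, so that $\operatorname{Hom}(\CC^a,\CC^b)=U_1\otimes U_2$. Let $e_D$ be the wedge product of the matrix units indexed by $D$. These vectors, for $|D|=n$, form a basis of
\begin{equation}\label{eq:cauchy}
\textstyle\bigwedge^n(U_1\otimes U_2)=\displaystyle\bigoplus_{\lambda\vdash n}S_\lambda U_1\otimes S_{\lambda'}U_2 .
\end{equation}
Here $\lambda'$ is the conjugate partition, and \eqref{eq:cauchy} is the dual Cauchy decomposition.

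\begin{lemma}\label{lem:rank}
The component of $e_D$ in $S_\lambda U_1\otimes S_{\lambda'}U_2$ has rank $m_\lambda(D)$.
\end{lemma}

\begin{proof}
Let $Z$ be the $\GL(U_1)$-module generated by $e_D$. By the density theorem, the multiplicity of $S_\lambda U_1$ in $Z$ is the rank in question. The dual $Z^*$ is the space of functions $g\mapsto\varphi(ge_D)$, with $\varphi$ a linear functional, under left translation.

Grouping the boxes by columns identifies $e_D$ with a tensor product of coordinate wedges in $\bigotimes_j\bigwedge^{|C_j|}U_1$. So these functions are spanned by the products of minors of $g$ with column sets $C_1,C_2,\dots$. Putting $X=g^T$ identifies $Z^*$ with $S^a_D(\CC)$, with the action twisted by inverse transpose. That twist replaces each irreducible module by its dual. Hence $Z\cong S^a_D(\CC)$, and (S1) finishes the proof.
\end{proof}

For $(g,h)\in\GL(U_1)\times\GL(U_2)$, let $\Phi(g,h)$ be the coefficient of $e_\lambda$ in $(g,h)^{-1}e_D$. The Young diagram of $\lambda$ is the only diagram with row sums $\lambda$ and column sums $\lambda'$. So $e_\lambda$ spans the weight space of weight $(\lambda,\lambda')$ in \eqref{eq:cauchy}. The coefficient of $e_\lambda$ is therefore a functional that vanishes on all other summands and has the form $\alpha\otimes\beta$ on the $\lambda$-summand. Thus
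\[
\Phi(g,h)=\langle g\alpha\otimes h\beta,\ e_D\rangle .
\]
The translates of $\alpha$ and of $\beta$ span the duals of the two irreducible factors. Lemma~\ref{lem:rank} gives two consequences:
\begin{enumerate}
\item[(i)] $\Phi$ is not identically zero if and only if $m_\lambda(D)>0$;
\item[(ii)] every matrix of the form $(\Phi(g_r,h_s))_{r,s}$ has rank at most $m_\lambda(D)$.
\end{enumerate}

Up to sign, $\Phi(g^{-1},h^{-1})$ is the $n\times n$ determinant
\[
\det\big(g_{ii'}h_{jj'}\big)_{(i,j)\in\lambda,\ (i',j')\in D}.
\]
It has degree $2n$. By (i) and the Schwartz--Zippel lemma, evaluating it at random integers in $[4n]$ is an $\mathsf{RP}$ test for $m_\lambda(D)>0$.

For complete flags $P$ in $\CC^a$ and $Q$ in $\CC^b$, put
\[
T(P,Q)=\{\varphi\in\operatorname{Hom}(\CC^a,\CC^b):\varphi(P_i)\subseteq Q_{b-\lambda_i}\text{ for all }i\}.
\]
For suitable coordinate flags $P^0,Q^0$, this is the space of matrices vanishing on the boxes of $\lambda$. Letting $\GL(U_1)$ act on $\CC^a$ by duality, we obtain
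\begin{equation}\label{eq:transverse}
\Phi(g,h)\ne0\iff \Mat_D\cap\, T(gP^0,hQ^0)=0.
\end{equation}

Let $F$ be a complete flag in $\CC^a\oplus\CC^b$. The Schubert cell $\Sigma^\circ_\lambda(F)$ consists of the $a$-planes $\Lambda$ for which $\dim(\Lambda\cap F_j)$ jumps exactly at the indices $j_i=b+i-\lambda_i$. Suppose that the graph $\Lambda$ of a map $A$ lies in this cell. Then $F$ induces a flag $P(A)$ on $\Lambda\cong\CC^a$. It also induces a flag $Q(A)$ on $(\CC^a\oplus\CC^b)/\Lambda$, which we identify with $\CC^b$ by $(v,w)\mapsto w-Av$. Explicitly,
\begin{equation}\label{eq:flags}
P_i(A)=\{v:(v,Av)\in F_{j_i}\},\qquad Q_{b-\lambda_i}(A)=\{w-Av:(v,w)\in F_{j_i}\}.
\end{equation}
The tangent space to the cell at $\Lambda$ is $T(P(A),Q(A))$.

\paragraph{The inequality.}
We adapt Belkale's construction of linearly independent invariants from the points of a Schubert intersection \cite{Belkale}. Take $F$ general and write $c=c_\lambda(D)$. By Kleiman's theorem \cite{Kleiman}, $Y_D$ meets the closure of $\Sigma^\circ_\lambda(F)$ transversally in $c$ points. These lie in the cell and are the graphs of distinct maps $A_1,\dots,A_c\in\Mat_D$. Choose $g_r,h_r$ with $g_rP^0=P(A_r)$ and $h_rQ^0=Q(A_r)$.

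Transversality and \eqref{eq:transverse} give $\Phi(g_r,h_r)\neq0$. Now let $r\ne s$. If $v\in P_i(A_r)$, then $(v,A_rv)\in F_{j_i}$. By \eqref{eq:flags}, $(A_r-A_s)v\in Q_{b-\lambda_i}(A_s)$. So $A_r-A_s$ is a nonzero element of $\Mat_D\cap T(P(A_r),Q(A_s))$, and $\Phi(g_r,h_s)=0$.

The $c\times c$ matrix $(\Phi(g_r,h_s))$ is therefore diagonal and invertible. By (ii), $c\le m_\lambda(D)$.

\paragraph{The supports.}
It remains to show that $m_\lambda(D)>0$ implies $c_\lambda(D)>0$. By (i) and \eqref{eq:transverse}, there are flags $P,Q$ with $\Mat_D\cap T(P,Q)=0$. Interleave them to form a flag $F$ in $\CC^a\oplus\CC^b$, taking the steps of $P$ at the indices $j_1,\dots,j_a$. The graph of the zero map then lies in $\Sigma^\circ_\lambda(F)$, with induced flags $P$ and $Q$. So $Y_D$ and this cell meet transversally at that point. By the implicit function theorem, they still meet for all flags near $F$, and these include general flags. Hence $c_\lambda(D)>0$. \qed

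\begin{thebibliography}{99}

\bibitem{Belkale} P. Belkale, Invariant theory of $\GL(n)$ and intersection theory of Grassmannians, \emph{Int. Math. Res. Not.} (2004).

\bibitem{Borodin} A. Borodin, On relating time and space to size and depth, \emph{SIAM J. Comput.} 6 (1977).

\bibitem{FFK} S. Fenner, L. Fortnow and S. Kurtz, Gap-definable counting classes, \emph{J. Comput. System Sci.} 48 (1994).

\bibitem{Fulton} W. Fulton, \emph{Young Tableaux}, Cambridge University Press, 1997.

\bibitem{HY} R. Hodges and H. Yin, A Schubert sandwich: $\#$P-hardness and conditional completeness, arXiv:2612.11453.

\bibitem{IPP} C. Ikenmeyer, I. Pak and G. Panova, Positivity of the symmetric group characters is as hard as the polynomial time hierarchy, \emph{Int. Math. Res. Not.} (2024).

\bibitem{JP} G. D. James and M. H. Peel, Specht series for skew representations of symmetric groups, \emph{J. Algebra} 56 (1979).

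\bibitem{Kleiman} S. Kleiman, The transversality of a general translate, \emph{Compositio Math.} 28 (1974).

\bibitem{LiuLR} R. I. Liu, An algorithmic Littlewood--Richardson rule, arXiv:0812.0435.

\bibitem{LiuForest} R. I. Liu, Matching polytopes and Specht modules, arXiv:0910.0523.

\bibitem{LiuThesis} R. I. Liu, \emph{Specht modules and Schubert varieties for general diagrams}, Ph.D. thesis, MIT, 2010.

\bibitem{Magyar} P. Magyar, Borel--Weil theorem for configuration varieties and Schur modules, \emph{Adv. Math.} 134 (1998).

\bibitem{MM} E. Mayr and A. Meyer, The complexity of the word problems for commutative semigroups and polynomial ideals, \emph{Adv. Math.} 46 (1982).

\bibitem{Mulmuley} K. Mulmuley, A fast parallel algorithm to compute the rank of a matrix over an arbitrary field, \emph{Combinatorica} 7 (1987).

\bibitem{Pak} I. Pak, What is a combinatorial interpretation?, in \emph{Open Problems in Algebraic Combinatorics}, Proc. Sympos. Pure Math. 110, AMS, 2024.

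\bibitem{PawLiu} B. Pawlowski, Cohomology classes of interval positroid varieties and a conjecture of Liu, arXiv:1410.7419.

\bibitem{PawPositroid} B. Pawlowski, A representation-theoretic interpretation of positroid classes, \emph{Adv. Math.} 429 (2023).

\bibitem{RS1} V. Reiner and M. Shimozono, Specht series for column-convex diagrams, \emph{J. Algebra} 174 (1995).

\bibitem{RS2} V. Reiner and M. Shimozono, Percentage-avoiding, northwest shapes and peelable tableaux, \emph{J. Combin. Theory Ser. A} 82 (1998).

\end{thebibliography}

\end{document}
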